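\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Planckian relaxation for the SYK model]{Planckian relaxation and quasinormal modes for the Sachdev--Ye--Kitaev model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The large $N$ two-point function of the Sachdev--Ye--Kitaev model, defined by its Schwinger--Dyson equations, is shown to decay in real time at the exact rate $(2\pi/q+o(1))T$ as the temperature $T$ tends to zero. This rate comes from a simple pole of the retarded Green's function. Away from a discrete set, the rescaled continuation of that function converges to the Green's function of the AdS$_2$ black hole. The results hold for every fixed even interaction order $q\geq4$.
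\end{abstract}

\maketitle

\section{Introduction}

The return to equilibrium of a large quantum system is encoded in the poles of its retarded Green's functions. By analogy with black holes \cite{HH}, these poles are called quasinormal frequencies (QNFs). The one nearest the real axis determines the relaxation time. Relaxation is called \emph{Planckian} if at low temperature this time is a constant multiple of $\hbar/k_BT$, whatever the microscopic energy scale. Such behavior is central to the theory of metals without quasiparticles \cite{HM}.

The standard example is the Sachdev--Ye--Kitaev (SYK) model \cite{SY,Ki,MS,CGPS}, which describes $N$ Majorana fermions with random $q$-body couplings of strength $J$. For $N=\infty$ its two-point function is governed by a closed system of Schwinger--Dyson equations. When $T\ll J$ it is customary to discard the time derivative in these equations. The resulting system has an explicit conformal solution, whose QNFs
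\begin{equation}\label{eq:ads}
-2\pi iT\,(1/q+j),\qquad j=0,1,2,\ldots,
\end{equation}
are those of a fermion on the AdS$_2$ black hole. This predicts the relaxation rate $2\pi T/q$.

The prediction involves an exchange of limits, since the relaxation rate is defined by letting $t\to\infty$ at fixed $T$. The discarded term is dominant at high frequencies, and at fixed $q$ there is no small parameter at frequencies comparable to $J$. Even convergence to the conformal solution in imaginary time would not settle the matter. A narrow resonance of small weight, at any frequency, is almost invisible in imaginary time but would dominate the late-time behavior.

This paper proves the prediction. Section \ref{s:fixed} establishes regularity at each fixed temperature, and Section \ref{s:euclid} compares the solution with the conformal one in imaginary time. The main step is Section \ref{s:real}, which rules out fine structure in the spectral density. At frequencies comparable to $T$ this is done by an entropy identity. At higher frequencies it follows because the equations improve small oscillations superlinearly. In Sections \ref{s:strip} and \ref{s:deep} the Green's function is continued to successively larger half-planes, with bounds that are uniform in the temperature.

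\subsection{Main results}\label{s:results}

Fix an even integer $q\geq4$, and set $\Delta=1/q$ and $\beta=1/T$. Any thermal two-point function of a Majorana fermion has the form
\begin{equation}\label{eq:lehmann}
\cG(\tau)=\int\frac{e^{-\om\tau}}{1+e^{-\beta\om}}\,d\mu(\om),\qquad 0\leq\Re\tau\leq\beta,
\end{equation}
where $\mu$ is an even probability measure on $\R$. The real-time correlator is $\cG(it)$. The self-energy $J^2\cG^{q-1}$ has the same representation, with a finite even measure $m\geq 0$ in place of $\mu$. Define the retarded functions
\[
G(z)=\int\frac{d\mu(\om)}{z-\om},\qquad \Sigma(z)=\int\frac{dm(\om)}{z-\om},\qquad \Im z>0.
\]
A \emph{solution of the Schwinger--Dyson equations} is a measure $\mu$ for which
\begin{equation}\label{eq:SD}
G(z)^{-1}=z-\Sigma(z).
\end{equation}
Evaluating \eqref{eq:SD} at the Matsubara frequencies gives the usual form of the equations \cite[Section 2]{MS}. Solutions exist for all $\beta,J>0$ (see Section \ref{s:rescale}), and the results below apply to every solution. They concern the $N=\infty$ equations; no statement is made about finite $N$. Let $b>0$ be defined by $\pi b^q=(1/2-\Delta)\tan\pi\Delta$.

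\begin{theo}\label{t:one}
Fix $A$ with $2\pi\Delta<A<2\pi(1-\Delta)$. If $\beta J$ is sufficiently large, then $G$ continues meromorphically to $\{\Im z>-A/\beta\}$ and has exactly one pole there. This pole is simple and of the form $-i\gamma$ with $\gamma>0$, and
\[
\beta\gamma\to\frac{2\pi}{q}\quad\text{as }\beta J\to\infty .
\]
Furthermore, for $t\geq0$ and $0\leq\tau<\beta$,
\[
\cG(\tau+it)=(\beta J)^{-2\Delta}\big(Ze^{i\gamma(\tau-\beta/2)}e^{-\gamma t}+R(\tau,t)\big),
\]
where $Z\to b(2\pi)^{2\Delta}$ as $\beta J\to\infty$. The remainder satisfies
\[
|R(\tau,t)|\leq C\sin(\pi\tau/\beta)^{-2\Delta}e^{-At/\beta}\quad(\tau>0),\qquad |R(0,t)|\leq C'e^{-At/\beta}.
\]
Here $C$ depends only on $q$ and $A$, while $C'$ may also depend on the solution.
\end{theo}

\noindent In particular $\cG(it)$ is asymptotic to a nonzero multiple of $e^{-\gamma t}$, so the relaxation time is $(q/2\pi+o(1))\,\hbar/k_BT$.

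The second result describes the rest of the spectrum. Define
\begin{equation}\label{eq:Gc}
G_c(z)=-ibc_\Delta\frac{\Gamma(\Delta-iz/2\pi)}{\Gamma(1-\Delta-iz/2\pi)},\qquad c_a=\frac{(2\pi)^{2a}}{2\,\Gamma(2a)\sin\pi a},
\end{equation}
and let $\cS$ be the set of odd integer multiples of $2\pi i/q$. All zeros and poles of $G_c$ belong to $\cS$.

\begin{theo}\label{t:two}
Fix $A,\eta>0$. If $\beta J$ is sufficiently large, then $\beta^{-1}(\beta J)^{2\Delta}G(z/\beta)$ continues meromorphically to $\{\Im z>-A\}$, and all of its poles there lie within distance $\eta$ of $\cS$. As $\beta J\to\infty$ this function converges to $G_c$, uniformly on compact subsets of $\{\Im z>-A\}\setminus\cS$.

If $2\pi(2+\Delta)<A<2\pi(3-\Delta)$, then for $\beta J$ large there are exactly three poles in $\{\Im z>-A\}$. They are simple and purely imaginary, and they converge to $-2\pi i(\Delta+j)$ for $j=0,1,2$.
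\end{theo}

\noindent Thus, in units of $T$, each frequency \eqref{eq:ads} is a limit of true QNFs, and the total residue near it converges to the conformal residue. Theorem \ref{t:two} does not decide whether further poles occur near the deeper points of $\cS$. If they do, the total residue near each point not in \eqref{eq:ads} tends to zero.

\subsection{Relation to previous works}

The conformal solution goes back to Sachdev--Ye \cite{SY} and Parcollet--Georges \cite{PG}, and to Kitaev \cite{Ki} for the Majorana model. Maldacena--Stanford \cite{MS} computed corrections to it, and solved the equations at all temperatures in the limit $q\to\infty$. These derivations are formal. At fixed $q$, the real-time equations were studied numerically by Eberlein--Kasper--Sachdev--Steinberg \cite{EKSS}, whose results are consistent with a thermalization rate proportional to $T$, and by Roberts--Stanford--Streicher \cite{RSS}.

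The closest earlier works are those of Dodelson \cite{Do} and Dodelson--Gupta--Mezei--Wang \cite{DGMW}. The first computes QNFs at infinite temperature and finds a tree-like pattern in the lower half-plane. The second follows this pattern numerically as the temperature is lowered, for $q=4$. It finds that the leading pole matches \eqref{eq:ads}, and gives evidence that a second pole does as well. It also anticipates that, in units of $T$, the poles away from the imaginary axis recede to infinity. Theorems \ref{t:one}, \ref{t:two} prove these three statements for every even $q\geq4$.

For rigorous work on the limit $N\to\infty$, see Gamarnik--Pernice--Schmidhuber--Zlokapa \cite{GPSZ} and He \cite{He} on the free energy. The existence of solutions of the form \eqref{eq:lehmann} at every temperature appears in \cite[Lemma 3.5]{He}. No earlier proof of the low-temperature relaxation rate seems to be available.

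Three of the arguments below adapt classical ideas. Lemma \ref{l:decay} is a weighted convolution algebra argument in the spirit of Chover--Ney--Wainger \cite{CNW}. The multiplier in Section \ref{s:euclid} is of the type introduced by Zames--Falb \cite{ZF} for monotone nonlinearities. Proposition \ref{p:entropy} is modeled on Boltzmann's $H$-theorem and on the Choquet--Deny theorem \cite{CD}.

\section{Preliminaries}

\subsection{Herglotz functions}\label{s:herglotz}

Write $\br z=(1+|z|^2)^{1/2}$, $F^\sharp(z)=\overline{F(\bar z)}$, and $\cC\mu(z)=\int(z-\om)^{-1}d\mu(\om)$. A Herglotz function is a holomorphic function on $\mathbb C_+=\{\Im z>0\}$ with nonnegative imaginary part, such as $-\cC\mu$ for $\mu\geq0$. The following facts are standard; see \cite{Don,Ga} for (a)--(c) and \cite[Chapter 3, Theorem 3.5]{GLS} for (d).

\begin{enumerate}\itemsep4pt
\item[(a)] A Herglotz function $F\not\equiv0$ has finite nonzero boundary values almost everywhere. The absolutely continuous part of its representing measure has density $\Im F/\pi$. Moreover, $F$ is determined by its values at the points $i\pi(2k+1)$, $k\geq0$, since these violate the Blaschke condition.
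\item[(b)] A family of Herglotz functions which is bounded at one point is normal. If $F_k\to F$ locally uniformly, then the representing measures $\mu_k$ converge vaguely and $\int\br\om^{-2}d\mu_k$ is bounded. If the $\mu_k$ vanish on an open interval, then the $F_k$ extend across it and converge locally uniformly there.
\item[(c)] If $\mu$ is a finite signed measure, then $|\{\om:|\cC\mu(\om+iy)|>a\}|\leq C\|\mu\|/a$ uniformly in $y\geq0$. Consequently $\int_I|\cC\mu|^{1/2}d\om\leq C(|I|\,\|\mu\|)^{1/2}$ for each interval $I$.
\item[(d)] Let $S$ be a finite complex measure on $[0,\infty)$, with $\hat S(z)=\int e^{izt}dS(t)$, and let $\eps>0$. If $\eps z-\hat S(z)\neq0$ for $\Im z\geq0$, then its reciprocal equals $\hat K$ for some $K\in L^1(0,\infty)$.
\end{enumerate}

\subsection{The rescaled equations}\label{s:rescale}

By scaling, assume $\beta=1$ from now on, so that $J$ stands for $\beta J$. Set
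\[
p=q-1,\qquad\alpha=1-2\Delta,\qquad\eps=J^{-2\Delta},\qquad f(\om)=(1+e^{-\om})^{-1}.
\]
In Section \ref{s:results}, $m$ is the sum of $J^2(f\mu)^{*p}$ and its reflection. Hence \eqref{eq:SD} is a fixed point problem for a weakly continuous self-map of the even probability measures with second moment at most $2^{1-p}J^2$. This set is convex and compact, so the Schauder--Tychonoff theorem gives a solution.

Now multiply $\mu,\cG,G$ by $J^{2\Delta}$ and $m,\Sigma$ by $J^{-2\Delta}$, keeping the same letters. The equations become
\begin{equation}\label{eq:main}
G=\cC\mu,\qquad\Sigma=\cC m,\qquad G^{-1}=\eps z-\Sigma,\qquad fm=(f\mu)^{*p}.
\end{equation}
Expanding at infinity gives
\begin{equation}\label{eq:moments}
\|\mu\|=J^{2\Delta},\qquad\int\om^2d\mu=2^{1-p}J^{2+2\Delta}.
\end{equation}
It is convenient to introduce the even measure $\nu$ and the real function $g$ given by
\[
\nu=\frac{\mu}{2\cosh(\om/2)},\qquad g(t)=\int e^{-i\om t}d\nu(\om).
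\]
The last equation in \eqref{eq:main} then reads $\nu^{*p}=m/(2\cosh(\om/2))$. Except in Section \ref{s:fixed}, or where stated, constants are independent of $\eps$ and of the solution.

\subsection{The conformal solution}

Let $\om_k=\pi(2k+1)$ and $F_a(\tau)=(\pi/\sin\pi\tau)^{2a}$. For $0\leq a<1$, with $c_0=1/\pi$,
\begin{equation}\label{eq:sine}
\int_0^1F_a(\tau)\sin\om_k\tau\,d\tau=c_a\frac{\Gamma(k+\frac12+a)}{\Gamma(k+\frac32-a)}>0
\end{equation}
by \cite[3.631]{GR}. For $a>0$, the function $F_a$ is the Laplace transform of
\[
(2\pi)^{2a-2}\Gamma(2a)^{-1}e^{\om/2}|\Gamma(a+i\om/2\pi)|^2.
\]
The conformal solution is $\cG_c=bF_\Delta$, and its retarded function is $G_c=\cC\rho_c$ from \eqref{eq:Gc}. The definition of $b$ is equivalent to $b^qc_\Delta c_{1-\Delta}=1$. Therefore the sine coefficients \eqref{eq:sine} of $\cG_c$ and $\cG_c^p$ are reciprocal. With $n_c=f\rho_c$, the reflection formula and Stirling's formula give
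\begin{equation}\label{eq:conformal}
n_c=|G_c|^2n_c^{*p},\qquad n_c^{*j}(\om)\asymp f(\om)\br\om^{2j\Delta-1}\quad(1\leq j\leq p).
\end{equation}
The function $\Sigma_c=-1/G_c$ is holomorphic in $\{\Im z>-2\pi(1-\Delta)\}$, where its only zero is a simple one at $-2\pi i\Delta$. Note that $1-\Delta=p\Delta$.

\section{Regularity at fixed temperature}\label{s:fixed}

\begin{lem}\label{l:ac}
The measures $\mu$ and $m$ have densities $\rho$ and $r$, and $r$ is bounded below by a positive constant on each compact set. Almost everywhere,
\begin{equation}\label{eq:rhor}
\rho=|G|^2r,\qquad|G|\leq(\pi r)^{-1},\qquad\rho r\leq\pi^{-2}.
\end{equation}
\end{lem}
\begin{proof}
Since $\nu\leq\mu/2$ and $\nu^{*p}\leq m/2$, Plancherel's theorem gives
\[
\int g(t)^qe^{-2y|t|}dt\leq\frac1{2\pi}\int|\Im G(\om+iy)|\,|\Im\Sigma(\om+iy)|\,d\om,\qquad y>0.
\]
By \eqref{eq:main}, the integrand on the right is at most $|G||\Im\Sigma|\leq1$. The set where $|\om|<2/\eps$ or $|\Sigma(\om+iy)|>1$ has measure bounded independently of $y$, by (c). Outside this set $|G|\leq1$, and $\int|\Im\Sigma|\,d\om=\pi\|m\|$. As $q$ is even, it follows that $g\in L^q$. By the Hausdorff--Young inequality applied to $g^p\in L^{q/p}$, the measure $\nu^{*p}$ has a density $\sigma\in L^q$. Thus $m$ has a density $r$. By (a), the absolutely continuous part of $\mu$ has density $\rho=|G|^2r\not\equiv0$.

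Let $a=\min(1,\rho/(2\cosh(\om/2)))$. Since $a$ is even, $a*a$ is continuous and positive on some interval $[-h,h]$. Now $\sigma\geq a*a*\nu^{*(p-2)}$. The support of $\nu^{*(p-2)}$ contains that of $\mu$, because $\mu$ is even and $p-2$ is odd. Hence $r$ is locally bounded below on the open $h$-neighborhood of $\operatorname{supp}\mu$, and $\rho>0$ almost everywhere on that neighborhood. This forces $\operatorname{supp}\mu=\R$. Finally, $|G|\leq|\Im\Sigma|^{-1}$ is locally bounded up to the real axis, so $\mu$ has no singular part and \eqref{eq:rhor} follows.
\end{proof}

Identify $\nu$ with its density, and let $n=f\rho$ and $u(t)=\int e^{-i\om t}n\,d\om=\cG(it)$. Then
\begin{equation}\label{eq:nrel}
n^{*p}=fr,\qquad n=|G|^2n^{*p},\qquad\Sigma(z)=-2i\int_0^\infty e^{izt}\Re u(t)^p\,dt.
\end{equation}
The next lemma will be used both at fixed $\eps$ and uniformly in $\eps$.

\begin{lem}\label{l:tail}
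Suppose that $n^{*(p-1)}(s)\geq cs^{1-4\Delta}$ for $0<s<\eta J$. Then
\[
\sup_{\Im z>0}|\Sigma(z)|\leq\|u\|_{L^p}^p\leq CJ^\alpha,
\]
where $C$ depends only on $q,c,\eta$.
\end{lem}
\begin{proof}
Let $I$ be an interval of length $\eta J$, and let $E=I\cap\{n>\Lambda\}$. If $\om\in E$ has at least half of $E$ to its left, then, since $1-4\Delta\geq0$,
\[
\pi^{-2}\geq n(\om)\,(n*n^{*(p-1)})(\om)\geq c\Lambda^2\int_0^{|E|/2}s^{1-4\Delta}ds.
\]
Thus $|E|\leq C\Lambda^{-1/\alpha}$. Also $|E|\leq\Lambda^{-1}\int_In$. The exponent $p'=p/(p-1)$ is the mean of $1$ and $1/\alpha$, so integration in $\Lambda$ gives $\int_In^{p'}\leq C(\int_In)^{1/2}$. Sum over $I_j=[j\eta J,(j+1)\eta J]$ and use Cauchy--Schwarz and \eqref{eq:moments}:
\[
\int n^{p'}\leq C\Big(\sum_j\br j^2\int_{I_j}n\Big)^{1/2}\leq CJ^\Delta .
\]
By Hausdorff--Young, $\|u\|_{L^p}^p\leq CJ^{\Delta(p-1)}=CJ^\alpha$.
\end{proof}

At fixed $\eps$ the hypothesis holds with $\eta=1$ and some $c>0$, because $n>0$ almost everywhere and $p-1\geq2$. Hence $\Sigma$ is bounded and continuous on $\{\Im z\geq0\}$, and $G$ is continuous there with $G=O(|z|^{-1})$. The densities $\rho,r$ are continuous, positive and bounded. Plancherel's theorem and \eqref{eq:rhor} now give a bound which does not depend on $\eps$:
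\begin{equation}\label{eq:Lq}
\int g^q\,dt=2\pi\int\nu\sigma\,d\om\leq\frac2\pi\int\frac{d\om}{4\cosh^2(\om/2)}=\frac2\pi .
\end{equation}

\begin{lem}\label{l:decay}
For each solution there exists $\delta>0$ such that $\Sigma$ extends to a bounded holomorphic function on $\{\Im z>-\delta\}$.
\end{lem}
\begin{proof}
Write $\Sigma=\hat S$ as in \eqref{eq:nrel}. By (d), $G=\hat K$ with $\varkappa=\|K\|_{L^1}<\infty$. By \eqref{eq:nrel},
\[
u=K*\tilde K*u^p,\qquad\tilde K(t)=\overline{K(-t)}.
\]
For $t_0$ large, split $S=S_1+S_2$ with $S_1=S1_{[0,t_0]}$. A Neumann series shows that $(\eps z-\hat S_1)^{-1}=\hat K_1$ with $\|K_1\|_{L^1}\leq3\varkappa/2$, and $K=K_1+K_1*S_2*K$. The entire function $\eps z-\hat S_1$ has finitely many zeros in $\{\Im z\geq-1\}$, and none in $\{\Im z\geq 0\}$. By (d), one can therefore choose $\delta>0$ with $\|e^{\delta t}K_1\|_{L^1}\leq2\varkappa$ and $e^{\delta t_0}\leq2$.

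For $L\geq0$, let $\|\cdot\|_w$ be the $L^1$ norm with the submultiplicative weight $w=e^{\delta\min(|t|,L)}$. Let $X(L)=\|u^p1_{|t|>t_0}\|_w$, so that $\|S_2\|_w\leq X(L)$. If $X(L)\leq1/(4\varkappa)$, then $\|K\|_w\leq4\varkappa$, and hence
\[
X(L)\leq\sup_{|t|>t_0}|u|^{p-1}\,\|u\|_w\leq16\varkappa^2\Big(2\|u\|_{L^p}^p+\frac1{4\varkappa}\Big)\sup_{|t|>t_0}|u|^{p-1}.
\]
Since $u(t)\to0$ as $|t|\to\infty$, the number $t_0$ can be fixed at the outset so that both the right-hand side and $X(0)$ are at most $1/(8\varkappa)$. By continuity, $X(L)\leq1/(8\varkappa)$ for every $L$. Thus $e^{\delta|t|}u^p\in L^1$.
\end{proof}

\section{The limit in imaginary time}\label{s:euclid}

For a function $\varphi$ on $(0,1)$ which is symmetric about $1/2$, write $\varphi_k=\int_0^1\varphi\sin\om_k\tau\,d\tau$. Let $x_k,s_k,x^c_k,s^c_k$ be these coefficients for $\cG,\cG^p,\cG_c,\cG_c^p$. Then $x_k=iG(i\om_k)>0$, and
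\[
1/x_k=\eps\om_k+s_k,\qquad1/x^c_k=s_k^c.
\]
Set $\ell_k=\log(x_k/x^c_k)$. Since $iG(iy)=\int y(y^2+\om^2)^{-1}d\mu$, its logarithm is a $1$-Lipschitz function of $\log y$. The same is true for $G_c$, so
\begin{equation}\label{eq:lip}
|\ell_k-\ell_j|\leq2|\log(\om_k/\om_j)|.
\end{equation}

\begin{prop}\label{p:euclid}
$\sum_{k\geq0}(k+1)^{-1-2\Delta}(e^{\ell_k}-1-\ell_k)\leq C\eps$.
\end{prop}
\begin{proof}
Let $W(\tau)=(\pi^{-1}\sin\pi\tau)^{1+2\Delta}$. The idea is to evaluate
\begin{equation}\label{eq:monotone}
\frac12\int_0^1W(\cG-\cG_c)(\cG^p-\cG_c^p)\,d\tau\geq0
\end{equation}
in terms of sine coefficients. By \cite[3.631]{GR}, for $l\geq1$,
\[
w_l=\int_0^1W\cos2\pi l\tau\,d\tau=-C\,\frac{\Gamma(l-\frac12-\Delta)}{\Gamma(l+\frac32+\Delta)},\qquad C>0.
\]
The symmetric matrix $L_{jk}=w_{|j-k|}-w_{j+k+1}$ therefore satisfies
\begin{equation}\label{eq:L}
-C|j-k|^{-2-2\Delta}\leq L_{jk}\leq0,\qquad j\neq k.
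\end{equation}
If $\varphi\sin\pi\tau\in L^1$, then $(W\varphi)_j=\sum_kL_{jk}\varphi_k$. Termwise integration is justified here because $|\sin\om_k\tau|\leq(2k+1)\sin\pi\tau$.

Define $M_{jk}=L_{jk}x_k^c/x_j^c$. Since $W\cG_c=(b/\pi)\sin\pi\tau$ and $W\cG_c^p=b^pF_{1/2-2\Delta}$, the row and column sums of this matrix are
\[
\sum_kM_{jk}=E\delta_{j0},\qquad\sum_jM_{jk}=E_k,
\]
where, by \eqref{eq:sine},
\[
E=\frac12\int_0^1W\cG_c^q\,d\tau,\qquad E_k=x^c_k(W\cG_c^p)_k\asymp(k+1)^{-1-2\Delta}.
\]
Moreover,
\begin{equation}\label{eq:flux}
\sum_{j\leq K}\sum_kM_{jk}\ell_k-\sum_{k\leq K}E_k\ell_k=\sum_{j\leq K<k}L_{jk}(\theta\ell_k-\theta^{-1}\ell_j),\qquad\theta=x_k^c/x_j^c.
\end{equation}
The sequence $x_k^c$ is decreasing, so $\om_j/\om_k\leq\theta\leq1$. By \eqref{eq:lip}, the last bracket is at most $C(1+|\ell_j|)(k-j)/(j+1)$ in absolute value. At fixed $\eps$, \eqref{eq:L} then shows that \eqref{eq:flux} is $O(K^{-2\Delta}\log^2K)$. The same computation with $\ell\equiv1$ gives $\sum E_k=E$.

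Let $y_j=(W\cG)_j$. By \eqref{eq:moments}, $\cG\in C^2[0,1]$, so $(W\cG)''\in L^s$ for some $s>1$. The Hausdorff--Young and H\"older inequalities show that $\sum\om_j|y_j|<\infty$, and then $2\sum\om_jy_j=(W\cG)'(0)=0$. Hence $\frac12\int W\cG^q=\sum y_js_j=\sum y_j/x_j$. Using \eqref{eq:L} and $e^x\geq1+x$,
\[
\frac{y_j}{x_j}=\sum_kM_{jk}e^{\ell_k-\ell_j}\leq\sum_kM_{jk}(1+\ell_k-\ell_j).
\]
Summing over $j$ and using \eqref{eq:flux},
\[
\frac12\int W\cG^q\leq E(1-\ell_0)+\sum_kE_k\ell_k .
\]
The two mixed terms in \eqref{eq:monotone} are
\[
\frac12\int W\cG\cG_c^p=\sum_kE_ke^{\ell_k},\qquad\frac12\int W\cG_c\cG^p=\frac{bs_0}{2\pi}=Ee^{-\ell_0}-\frac{\eps b}2.
\]
The first identity holds because the sine series of $\cG$ converges boundedly and $W\cG_c^p\in L^1$. Substitution into \eqref{eq:monotone} yields
\[
E(e^{-\ell_0}-1+\ell_0)+\sum_kE_k(e^{\ell_k}-1-\ell_k)\leq\eps b/2.
\]
The first term is nonnegative, which completes the proof.
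\end{proof}

\begin{cor}\label{c:weak}
As $\eps\to0$, $G\to G_c$ locally uniformly in $\mathbb C_+$. If $\lambda\to\infty$ and $\lambda/J\to0$, then
\[
\lambda^\alpha G(\lambda z)\to G_*(z)=-iB_*(-iz)^{-\alpha},\qquad B_*=(2\pi)^\alpha bc_\Delta,
\]
locally uniformly in $\mathbb C_+$.
\end{cor}
\begin{proof}
Each $\ell_k$ tends to zero, so the first statement follows from (a) and (b). For the second, fix $y,h>0$. By Proposition \ref{p:euclid}, some $\om_k\in[\lambda y,(1+h)\lambda y]$ satisfies $e^{\ell_k}-1-\ell_k\leq C_{y,h}(\lambda/J)^{2\Delta}$. Since $h$ is arbitrary, the Lipschitz property gives $G(i\lambda y)/G_c(i\lambda y)\to1$. Now apply Stirling's formula and (b).
\end{proof}

\section{The spectral density on the real axis}\label{s:real}

Corollary \ref{c:weak} only gives weak convergence of the spectral densities. This section shows that they do not oscillate.

\subsection{Thermal frequencies}

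Let $\nu_c=\rho_c/(2\cosh(\om/2))$ and $\sigma_c=\nu_c^{*p}$. Then $\nu_c=|G_c|^2\sigma_c$ and $ce^{-|\om|}\leq\nu_c\leq Ce^{-|\om|/2}$.

\begin{prop}\label{p:entropy}
As $\eps\to0$, $\nu\to\nu_c$ in $L^1(\R)$.
\end{prop}
\begin{proof}
By Corollary \ref{c:weak} and (b), $\nu\to\nu_c$ against bounded continuous functions, and each moment of $\nu$ is bounded. Define
\[
\cN=\nu^{*(p-1)},\qquad Y=\nu_c*\cN,\qquad h=\nu/\nu_c,\qquad H=\sigma/Y.
\]
Then $Y\to\sigma_c$ locally uniformly, and $ce^{-|\om|}\leq Y\leq C$.

(1) Consider the symmetric measure $d\Pi=\nu_c(\om)\nu_c(\om')\cN(\om-\om')\,d\om\,d\om'$ on $\R^2$, whose marginals have density $\nu_cY$. The function $X=h(\om')/H(\om)$ satisfies $\int(X-1)\,d\Pi=0$. Since $\nu=|G|^2\sigma$,
\[
\log X=\big(\log h(\om')-\log h(\om)\big)+V(\om),\qquad V=2\log|G/G_c|+\log(Y/\sigma_c).
\]
The function $\log(iG)$ is holomorphic in $\mathbb C_+$ with imaginary part bounded by $\pi/2$, and it converges locally uniformly to $\log(iG_c)$. Transplanted to the disc, it is bounded in the Hardy space $H^2$. Hence $\log|G|\to\log|G_c|$ weakly in $L^2(\br\om^{-2}d\om)$. It follows that $V\in L^1(\Pi)$ and $\int V\,d\Pi\to0$.

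The bracket above is antisymmetric, and its positive part is at most $X+|V|$. It is therefore integrable, with integral zero. This gives the entropy identity
\begin{equation}\label{eq:entropy}
\int(X-1-\log X)\,d\Pi=-\int V\,d\Pi\to0.
\end{equation}
Let $c_\eps$ be a median of $\log h$ on $[0,1]$, and set $\varphi=\tanh(\log h-c_\eps)$ and $\varphi_1=\tanh(\log H-c_\eps)$. The integrand on the left of \eqref{eq:entropy} is nonnegative and vanishes only at $X=1$. Since the family $\cN$ is tight, for each $L$,
\begin{equation}\label{eq:inv1}
\int_{|\om|\leq L}\int|\varphi(\om-s)-\varphi_1(\om)|^2\cN(s)\,ds\,d\om\to0 .
\end{equation}
By the triangle inequality and tightness, it follows that for each $L$,
\begin{equation}\label{eq:inv2}
\int_{|\om|\leq L}\int|\varphi(\om+s)-\varphi(\om)|^2(\cN*\cN)(s)\,ds\,d\om\to0.
\end{equation}

(2) The function $\psi=(g/g(0))^2$ is a characteristic function with values in $[0,1]$. It is uniformly Lipschitz, and $\int\psi^{q/2}\leq C$ by \eqref{eq:Lq}. Let $t\neq0$. Since $1-\psi(jt)\leq j^2(1-\psi(t))$, one has $\psi(jt)\geq3/4$ for all integers $|j|\leq(4-4\psi(t))^{-1/2}$. Then $\psi\geq1/2$ on disjoint intervals of length $c\min(|t|,1)$ about these points. Comparison with the integral bound gives $1-\psi(t)\geq c\min(t^2,1)$. The Fourier transform of $\cN*\cN$ is $g^{2p-2}$, and it therefore satisfies
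\begin{equation}\label{eq:nonlattice}
g(0)^{2p-2}-g(t)^{2p-2}\geq c\min(t^2,1).
\end{equation}

(3) Let $\chi_L=\chi(\cdot/L)$, where $\chi\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$. Note that $\|\chi_L(\cdot+s)-\chi_L\|_{L^2}^2\leq Cs^2/L$. By \eqref{eq:inv2}, \eqref{eq:nonlattice} and Plancherel's theorem,
\[
\limsup_{\eps\to0}\int\min(t^2,1)\,|\widehat{\chi_L\varphi}(t)|^2dt\leq C/L .
\]
The integral controls $\|(\chi_L\varphi)(\cdot+s)-\chi_L\varphi\|_{L^2}^2$ for $s$ in any fixed bounded set. Since $L$ is arbitrary, $\varphi$ minus its mean tends to zero in $L^2$ on each bounded interval. By the choice of $c_\eps$, in fact $\varphi\to0$ in $L^2_{\mathrm{loc}}$. The same then holds for $\varphi_1$ by \eqref{eq:inv1}.

Thus $e^{-c_\eps}h$ and $e^{-c_\eps}H$ tend to $1$ locally in measure. By \eqref{eq:Lq} and Hausdorff--Young, $H$ is bounded in $L^q(0,1)$, hence uniformly integrable there. Since $\int_0^1H\to1$, this forces $c_\eps\to0$. So $\nu\to\nu_c$ locally in measure. The total masses converge, and Scheff\'e's lemma finishes the proof.
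\end{proof}

\subsection{A dichotomy at high frequencies}

Consider a sequence of solutions with $\eps_k\to0$, and scales $\lambda_k\to\infty$. Rescale the $k$th solution by setting
\[
G_k(z)=\lambda_k^\alpha G(\lambda_kz),\qquad\rho_k(\om)=\lambda_k^\alpha\rho(\lambda_k\om),\qquad r_k(\om)=\lambda_k^{-\alpha}r(\lambda_k\om),
\]
and let $n_k(\om)=f(\lambda_k\om)\rho_k(\om)$. Then
\[
G_k^{-1}=(\lambda_k/J_k)^{2\Delta}z-\cC r_k,\qquad r_k=(1+e^{-\lambda_k\om})\,n_k^{*p}.
\]

\begin{lem}\label{l:gap}
Suppose that $G_k\to G_\infty\not\equiv0$ locally uniformly in $\mathbb C_+$. Assume that on $(-a_1,a_1)$ the representing measure of $-G_\infty$ has a density $\rho_\infty$, and that $|G_\infty(\om)|\leq B|\om|^{-\alpha}$ almost everywhere there. For $0<a<a_1$, define
\[
D(a)=\sup_{0<a'\leq a}\ \limsup_{k\to\infty}\ (a')^{-2\Delta}\int_0^{a'}|\rho_k-\rho_\infty|\,d\om .
\]
Then $D(a)\leq CB^{3/2}D(a)^{p/2}$, where $C$ depends only on $q$. Furthermore, if $D(a/2)=0$, then $D(a)=0$.
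\end{lem}
\begin{proof}
Fix $a'\leq a$, and let
\[
e_k=(\rho_k-\rho_\infty)1_{(0,a')},\qquad r_\infty=(\rho_\infty1_{(0,a')})^{*p},\qquad Q=\limsup_k\|e_k^{*p}\|_{L^1(0,a')}.
\]
The limit measure has no atom at the origin. Hence $n_k-\rho_k1_{\om>0}\to0$ in the convolution algebra $L^1(e^{-\om}d\om)$. The functions $e_k$ tend to zero weakly as measures, so their convolutions with a fixed $L^1$ function tend to zero in $L^1$. Expanding the $p$th convolution power,
\begin{equation}\label{eq:expand}
r_k=r_\infty+e_k^{*p}+o(1)\quad\text{in }L^1_{\mathrm{loc}}(0,a').
\end{equation}

Let $\chi\in C_c((0,a');[0,1])$ equal $1$ near a compact interval $I\subset[a'/2,a')$. By \eqref{eq:expand}, $\chi r_k\to\chi r_\infty$ weakly. The Herglotz functions $G_k^{-1}+\cC(\chi r_k)$ thus converge in $\mathbb C_+$, and by (b) they converge uniformly on $I$. Therefore, on $I$,
\[
G_k^{-1}-G_\infty^{-1}=-\cC(\chi(r_k-r_\infty))+o(1).
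\]
There is also the pointwise inequality
\[
(\rho_\infty-\rho_k)_+\leq C|G_\infty|^{3/2}\,|G_k^{-1}-G_\infty^{-1}|^{1/2}.
\]
Indeed, where $|G_\infty||G_k^{-1}-G_\infty^{-1}|\leq1/2$ it follows by estimating $|G_k-G_\infty|$, and elsewhere it follows from $\pi\rho_\infty\leq|G_\infty|$. Apply (c) and let $I$ exhaust $[a'/2,a')$ to obtain
\[
\limsup_k\int_{a'/2}^{a'}(\rho_\infty-\rho_k)_+\leq CB^{3/2}(a')^{(1-3\alpha)/2}Q^{1/2}.
\]
Since $Q\leq D(a)^p(a')^{1+\alpha}$, the right-hand side is at most $CB^{3/2}D(a)^{p/2}(a')^{2\Delta}$. Sum this estimate over dyadic intervals, which is permitted because $\rho_\infty$ is integrable. As $\int e_k\to0$, one has $\int|e_k|=2\int(-e_k)_++o(1)$, and the first statement follows.

If $p$ positive numbers have sum less than $a$, one of them is less than $a/2$. Hence $D(a/2)=0$ implies $Q=0$ for each $a'\leq a$, and the same argument gives $D(a)=0$.
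\end{proof}

\begin{prop}\label{p:middle}
For each $d>0$ there exists $\eta>0$ such that
\[
\lambda^{-2\Delta}\int_0^\lambda|\rho-\rho_c|\,d\om\leq d,\qquad1\leq\lambda\leq\eta J.
\]
\end{prop}
\begin{proof}
It suffices to consider small $d$. If the statement fails, there is a sequence of solutions for which the left-hand side first reaches $d$ at some $\lambda_k\geq1$, with $\lambda_k/J_k\to0$. By Proposition \ref{p:entropy}, $\lambda_k\to\infty$, and the left-hand side equals $d$ at $\lambda_k$. By Corollary \ref{c:weak}, $G_k\to G_*$. The rescalings of $\rho_c$ converge in $L^1_{\mathrm{loc}}$ to the density $\rho_*$ of $G_*$, so $D(1)=d$. Lemma \ref{l:gap} then gives $d\leq CB_*^{3/2}d^{p/2}$. This is impossible for small $d$, since $p\geq3$.
\end{proof}

\subsection{Uniform bounds}

\begin{prop}\label{p:real}
There exists $B>0$ such that, for all sufficiently small $\eps$,
\begin{equation}\label{eq:Gbound}
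|G(z)|\leq B\br{\Re z}^{-\alpha},\qquad\Im z\geq0.
\end{equation}
Furthermore, if $\eps_k\to0$ and the real numbers $x_k,h_k$ satisfy $x_k=O(J_k)$ and $h_k=o(\br{x_k})$, then
\begin{equation}\label{eq:flat}
r(x_k+h_k)-r(x_k)=o(\br{x_k}^\alpha).
\end{equation}
\end{prop}
\begin{proof}
(1) Apply Proposition \ref{p:middle} with a small $d$. Let $0\leq\om\leq\eta J$, $\lambda=\max(\om,1)$, and $j\in\{p-1,p\}$. On $[-1,\lambda]$, the bound $n\geq n_c/2\geq c\lambda^{-\alpha}$ holds outside a set of measure $Cd\lambda$. In the integral defining $n^{*j}(\om)$, restrict $j-1$ of the variables to $[\lambda/2j,\lambda/j]$. The remaining variable then lies in $[-1,\lambda]$. If $d$ is small, all $j$ variables avoid the exceptional set on at least half of this region. Hence
\[
n^{*j}(\om)\geq c\br\om^{2j\Delta-1},\qquad0\leq\om\leq\eta J.
\]
The case $j=p$ shows that $r\geq c\br\om^\alpha$ for $|\om|\leq\eta J$. The case $j=p-1$ and Lemma \ref{l:tail} show that $|\Sigma|\leq CJ^\alpha=C\eps J$. So there exists $C_1\geq1$ such that $|G(\om)|\leq2/(\eps|\om|)\leq2|\om|^{-\alpha}$ for $|\om|\geq C_1J$.

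(2) To treat $\eta J\leq|\om|\leq C_1J$, take any sequence $\eps_k\to0$ and rescale with $\lambda_k=J_k$. By \eqref{eq:moments}, the $\rho_k$ are probability densities with bounded second moments. After passing to a subsequence, $G_k\to G_\infty\not\equiv0$.

Call $a>0$ admissible if there exists $c>0$ such that $r_k\geq c|\om|^\alpha$ on $[-a,a]$ for all large $k$. By (1), $\eta$ is admissible. If $a$ is admissible, then on $(-a,a)$ one has $\rho_k\leq C|\om|^{-\alpha}$ by \eqref{eq:rhor}, and $\Im G_\infty^{-1}\geq\pi c|\om|^\alpha$ almost everywhere. Thus Lemma \ref{l:gap} applies with $a_1=a$, and $\rho_\infty>0$ almost everywhere on $(0,a)$.

By Proposition \ref{p:middle}, for each $d>0$ and all sufficiently small $a'$,
\[
\limsup_k\|\rho_k-\rho_*\|_{L^1(0,a')}\leq d(a')^{2\Delta}.
\]
The weak limit $\rho_\infty$ obeys the same bound, so $D(a')\to0$ as $a'\to0$. The first statement of Lemma \ref{l:gap} now forces $D(a')=0$ for small $a'$. The second extends this to every $a'<a$.

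Consequently $v_k=\min(n_k,1)1_{(0,3a/4)}$ converges in $L^1\cap L^2$ to a function which is positive almost everywhere on $(0,3a/4)$. Then $v_k^{*p}\leq r_k$ converges uniformly to a continuous function which is positive on $[a,2a]$. So $2a$ is admissible. It follows that every $a$ is admissible, and that $\rho_k\to\rho_\infty$ in $L^1(0,a)$ for every $a$.

Since the original sequence was arbitrary, $r\geq c\br\om^\alpha$ for $|\om|\leq C_1J$ and all small $\eps$. Together with \eqref{eq:rhor} and (1), this proves \eqref{eq:Gbound} on the real axis. The maximum principle for $(z+i)^\alpha G(z)$ extends it to $\mathbb C_+$.

(3) It suffices to prove \eqref{eq:flat} along subsequences, and with $x_k\geq0$. By Proposition \ref{p:entropy} and \eqref{eq:Gbound}, $\nu\to\nu_c$ in $L^1\cap L^2$. Hence $\sigma\to\sigma_c$ uniformly, which settles the case of bounded $x_k$.

If $x_k\to\infty$, rescale with $\lambda_k=x_k$ when $x_k/J_k\to0$, and with $\lambda_k=J_k$ when $x_k/J_k$ has a positive limit. By Proposition \ref{p:middle} in the first case and by (2) in the second, $n_k$ converges in $L^1(0,a)$ for every $a$ along a subsequence. Also $n_k\leq Cf(\lambda_k\om)|\om|^{-\alpha}$. Fix a compact set $I\subset(0,\infty)$ and a small $\kappa>0$. The functions $(n_k1_{\om>\kappa})^{*p}$ converge uniformly on $I$ to a continuous function. In the integral defining $n_k^{*p}$ on $I$, the largest variable is at least $\min I/p$, and $n_ke^{-\om}$ is bounded there. Hence on $I$,
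\[
0\leq n_k^{*p}-(n_k1_{\om>\kappa})^{*p}\leq C_I\int_{\om\leq\kappa}n_ke^{-\om}d\om\leq C_I'\kappa^{2\Delta}+o(1).
\]
So $r_k$ converges locally uniformly on $(0,\infty)$ to a continuous function, and \eqref{eq:flat} follows.
\end{proof}

\section{Continuation below the real axis}\label{s:strip}

Write $\Phi=n^{*p}$. The following identities hold on the real axis, and they persist under analytic continuation:
\begin{equation}\label{eq:cont}
\begin{gathered}
n=\frac{f\,(G^\sharp-G)}{2\pi i}=GG^\sharp\Phi,\qquad n(-z)=e^{-z}n(z),\\
r(z)=\Phi(z)+\Phi(-z)=(1+e^{-z})\Phi(z),\qquad\Sigma=\Sigma^\sharp-2\pi ir.
\end{gathered}
\end{equation}
The basic gain is that convolution adds widths of strips. Suppose that $v_1,\ldots,v_p$ satisfy $|v_j(z)|\leq Cn_c(\Re z)$, with $v_j$ holomorphic in $|\Im z|<\delta_j$. Let $\delta=\sum\delta_j$; some $\delta_j$ may vanish, in which case the bound is required only on $\R$. Then
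\begin{equation}\label{eq:widths}
(v_1*\cdots*v_p)(z)=\int_{s_1+\cdots+s_p=0}\ \prod_jv_j(s_j+\delta_jz/\delta)
\end{equation}
is holomorphic in $|\Im z|<\delta$. By \eqref{eq:conformal}, it is $O(\br z^\alpha)$ there.

\subsection{The first strip}

The next lemma transfers the bound \eqref{eq:Gbound} below the real axis.

\begin{lem}\label{l:transfer}
Let $\eps_k\to0$, $x_k\in\R$ and $0<\delta_k\leq2$, with $\delta_k=o(\br{x_k})$. Fix $L>L'>0$. Suppose that $r$ is holomorphic, and $O(\br z^\alpha)$ uniformly in $k$, on
\[
\{|\Im z|<\delta_k\}\cup\{|\Re z-x_k|<\delta_k,\ |\Im z|<L\delta_k\}.
\]
If $z_k=x_k-iy_k\delta_k$ with $0\leq y_k\leq L'$, then
\[
\liminf_k\ \br{x_k}^{-\alpha}|\eps_kz_k-\Sigma(z_k)|\geq1/B.
\]
\end{lem}
\begin{proof}
The functions $U_k(\zeta)=\br{x_k}^{-\alpha}(r(x_k+\delta_k\zeta)-r(x_k))$ are holomorphic and $O(\br\zeta^\alpha)$ on a fixed connected domain. Shifting the contour in $\Sigma=\cC r$ gives
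\[
\br{x_k}^{-\alpha}\big(\Sigma(\bar z_k)-\Sigma(x_k)\big)=\int_{\Im\zeta=-1/2}U_k(\zeta)\Big(\frac1{iy_k-\zeta}+\frac1\zeta\Big)d\zeta,
\]
since the kernel has integral zero. By \eqref{eq:cont},
\[
\Sigma(z_k)-\Sigma(x_k)=\overline{\Sigma(\bar z_k)-\Sigma(x_k)}-2\pi i\br{x_k}^\alpha U_k(-iy_k).
\]
As $\alpha<1$, it follows that $\Sigma(z_k)-\Sigma(x_k)=O(\br{x_k}^\alpha)$.

Pass to a subsequence. If $|x_k|/J_k\to\infty$, the conclusion follows because $|\Sigma(x_k)|\leq CJ_k^\alpha$ and $\eps_k|x_k|^{1-\alpha}\to\infty$. If $x_k=O(J_k)$, then $U_k\to0$ on the real axis by \eqref{eq:flat}, hence locally uniformly by Vitali's theorem. By dominated convergence, $\Sigma(z_k)-\Sigma(x_k)=o(\br{x_k}^\alpha)$. The conclusion then follows from \eqref{eq:Gbound}.
\end{proof}

\begin{prop}\label{p:strip}
Fix $0<\delta_*<2\pi\Delta$. There exists $M>0$ such that, for all sufficiently small $\eps$, $G$ is holomorphic and satisfies $|G(z)|\leq M\br{\Re z}^{-\alpha}$ in $\{\Im z>-\delta_*\}$. Moreover, $\Sigma$ is holomorphic in $\{\Im z>-p\delta_*\}$ and converges to $\Sigma_c$ locally uniformly there.
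\end{prop}
\begin{proof}
Choose $M$ larger than both $B$ and $\sup_{\Im z\geq-\delta_*}\br{\Re z}^\alpha|G_c(z)|$. For each solution, let $\delta\leq\delta_*$ be the largest number such that $G$ is holomorphic and obeys the stated bound in $\{\Im z>-\delta\}$. By Lemma \ref{l:decay} and \eqref{eq:Gbound}, $\delta>0$.

Since $\delta_*<\pi/2$, \eqref{eq:cont} gives $|n(z)|\leq CMn_c(\Re z)$ for $|\Im z|<\delta$. By \eqref{eq:widths}, $\Phi$ and $r$ are holomorphic and $O(\br z^\alpha)$ for $|\Im z|<p\delta$, uniformly in $\eps$. Hence $\Sigma$ is holomorphic in $\{\Im z>-p\delta\}$, where
\[
\Sigma(z)-\Sigma(i)=\int_{\Im\om=-y}r(\om)\Big(\frac1{z-\om}-\frac1{i-\om}\Big)d\om,\qquad\Im z>-y>-p\delta .
\]
If $\eps_k\to0$ and $\delta_k\to\delta_\infty>0$, this formula, Corollary \ref{c:weak} and Vitali's theorem show that
\begin{equation}\label{eq:vitali}
\Sigma\to\Sigma_c\quad\text{locally uniformly in }\{\Im z>-p\delta_\infty\}.
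\end{equation}

Suppose now that $\delta_k<\delta_*$ along a sequence $\eps_k\to0$. By maximality there exist $z_k$, with real parts $x_k$, such that
\[
-\min(2\delta_k,\delta_*)\leq\Im z_k\leq0,\qquad|\eps_kz_k-\Sigma(z_k)|<\br{x_k}^\alpha/M .
\]
If $\delta_k=o(\br{x_k})$ along a subsequence, this contradicts Lemma \ref{l:transfer} with $L=3$ and $L'=2$. Otherwise, along a subsequence $\delta_k\to\delta_\infty>0$ and $z_k$ converges. Then \eqref{eq:vitali} contradicts the choice of $M$. So $\delta=\delta_*$ for small $\eps$, and the last statement is \eqref{eq:vitali}.
\end{proof}

\subsection{Meromorphic continuation}

Let
\[
\Omega(A,\eta)=\{|\Im z|<A,\ \operatorname{dist}(z,\cS)>\eta\}.
\]
Call $A\geq2\pi\Delta$ \emph{regular} if the following holds for each $\eta>0$: for all sufficiently small $\eps$, $\Phi$ is meromorphic in $|\Im z|<A$, and $|\Phi(z)|\leq C\br z^\alpha$ on $\Omega(A,\eta)$ with $C$ independent of $\eps$. The proof of Proposition \ref{p:strip} shows that each $A\in[2\pi\Delta,2\pi(1-\Delta))$ is regular, with $\Phi$ holomorphic in the strip.

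\begin{lem}\label{l:regular}
Let $A$ be regular, $A'<A$, and $\eta>0$. For small $\eps$, $G$ is meromorphic in $\{\Im z>-A\}$, $n$ is meromorphic in $\{|\Im z|<A\}$, and
\[
|G(z)|\leq C\br z^{-\alpha},\qquad|n(z)|\leq Cn_c(\Re z),\qquad z\in\Omega(A',\eta).
\]
Furthermore, $G\to G_c$ locally uniformly in $\{\Im z>-A\}\setminus\cS$.
\end{lem}
\begin{proof}
By \eqref{eq:cont} and Proposition \ref{p:strip}, $\Sigma$ is meromorphic in $\{\Im z>-A\}$. It is bounded on each compact subset of $\{\Im z>-A\}\setminus\cS$ for small $\eps$. By Vitali's theorem it converges there to $\Sigma_c$, which has no zeros outside $\cS$. This gives the convergence of $G=(\eps z-\Sigma)^{-1}$, and the bound on $G$ for bounded $\Re z$.

Lemma \ref{l:transfer}, applied with $\delta_k=\pi\Delta$ to sequences with $|x_k|\to\infty$, gives the bound for large $|\Re z|$. The bound on $n$ follows from $n=GG^\sharp\Phi$ when $\Re z\geq0$, and then from $n(-z)=e^{-z}n(z)$.
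\end{proof}

\begin{proof}[Proof of Theorem \ref{t:one}]
After increasing $A$ slightly, assume that $iA\notin\cS$. By Proposition \ref{p:strip}, $\eps z-\Sigma$ converges to $1/G_c$ locally uniformly on a neighborhood of $\{\Im z\geq-A\}$. By Lemma \ref{l:regular}, its zeros in this half-plane stay in a bounded set. Hurwitz's theorem shows that there is exactly one zero, that it is simple, and that it tends to $-2\pi i\Delta$. Since $\mu$ is even, the poles of $G$ are symmetric under $z\mapsto-\bar z$. The pole therefore has the form $-i\gamma$.

By \eqref{eq:cont}, $-i\gamma$ is the only pole of $n$ with $-A\leq\Im z\leq0$. Shift the contour in
\[
\cG(\tau+it)=\int n(\om)e^{-\om(\tau+it)}d\om
\]
to the line $\Im\om=-A$. The residue contributes the leading term, with $Z=-2\pi ie^{i\gamma/2}\operatorname{Res}_{-i\gamma}n$. This converges to the corresponding quantity for $n_c$, which equals $b(2\pi)^{2\Delta}$ by the behavior of $\cG_c(\tau+it)$ as $t\to\infty$.

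By Lemma \ref{l:regular}, the shifted integral is at most $C\cG_c(\tau)e^{-At}$ for $0<\tau<1$. For $\tau=0$, fix the solution. Then $\Sigma=O(|z|^\alpha)$ in the strip by \eqref{eq:cont}, so $G=O(|z|^{-1})$ and $n=O(|z|^{\alpha-2})$ at infinity. This is integrable, so the shifted integral is $O(e^{-At})$. Undoing the rescaling of Section \ref{s:rescale} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:two}}\label{s:deep}

It remains to enlarge the set of regular numbers. The poles of $n$ are removed by subtracting a function whose convolution powers can be computed explicitly.

\begin{lem}\label{l:step}
If $A$ is regular, then so is $A+\pi\Delta/2$.
\end{lem}
\begin{proof}
Choose $A'\in(A-\pi\Delta/2,A)$ with $iA'\notin\cS$. Let $\eta$ be so small that the closed discs of radius $3\eta$ about the points of $\cS$ do not meet the lines $|\Im z|=A'$ or the strip $|\Im z|\leq\pi\Delta$. Let $Q$ be the sum of the principal parts of $e^{z^2}n(z)$ at its poles in $|\Im z|<A'$. Set
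\[
n'=e^{-z^2}Q,\qquad n''=n-n'.
\]
Write $Q$ as a Cauchy integral over circles of radius $2\eta$. Lemma \ref{l:regular} then shows that $Q$ is uniformly bounded wherever $\operatorname{dist}(z,\cS)\geq3\eta$. The function $n''$ is holomorphic in $|\Im z|<A'$. By Lemma \ref{l:regular} and the maximum principle, $|n''(z)|\leq Cn_c(\Re z)$ in that strip. The same bound holds for $n'$ in $|\Im z|<\pi\Delta$.

Expand $\Phi=(n'+n'')^{*p}$. By \eqref{eq:widths}, each term containing a factor $n''$ is holomorphic and $O(\br z^\alpha)$ in $|\Im z|<A'+\pi\Delta$. The remaining term is
\[
(n')^{*p}(z)=\frac1{2\pi}\int e^{izt}v(t)^pdt,\qquad v(t)=\int e^{-i\om t}n'(\om)\,d\om .
\]
Fix $y>A'+\pi\Delta+1$. For $t\geq0$, shifting the contour to $\Im\om=-y$ gives
\begin{equation}\label{eq:P}
v(t)=P(t)+O(e^{-yt}),\qquad P(t)=-\oint n'(\zeta)e^{-i\zeta t}d\zeta ,
\end{equation}
uniformly in $\eps$. The integral is over the circles of radius $3\eta$ about the points of $\cS$ with $-A'<\Im\zeta<0$. The function $P$ is a uniformly bounded exponential polynomial, so $v^p=P^p+O(e^{-yt})$. Furthermore,
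\[
\int_0^\infty e^{izt}P(t)^pdt=-i\oint\cdots\oint\frac{n'(\zeta_1)\cdots n'(\zeta_p)}{z-\zeta_1-\cdots-\zeta_p}\,d\zeta_1\cdots d\zeta_p
\]
is a rational function of $z$. Since $p$ is odd, a sum of $p$ elements of $\cS$ belongs to $\cS$. This function is therefore uniformly bounded wherever $\operatorname{dist}(z,\cS)>4p\eta$. The half-line $t\leq0$ is treated in the same way, using the circles in the upper half-plane. Since $\eta$ can be arbitrarily small and $A'+\pi\Delta>A+\pi\Delta/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
By Lemma \ref{l:step}, every $A\geq2\pi\Delta$ is regular. The first part of the theorem is then contained in Lemma \ref{l:regular}.

For the second part, restrict attention to $A<2\pi(3-\Delta)$. The following statement is proved by induction along the steps of Lemma \ref{l:step}:
\begin{enumerate}
\item[$(*)$] For small $\eps$, the poles of $\Phi$ in $-A<\Im z<0$ are simple. There is at most one near each of $-2\pi i(1-\Delta)$ and $-2\pi i(2-\Delta)$, and there are no others.
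\end{enumerate}
This holds for $A<2\pi(1-\Delta)$, when there are no poles at all.

Assume $(*)$, and let $A'<A$ with $iA'\notin\cS$. By \eqref{eq:cont}, the poles of $\Sigma$ obey the same description as those of $\Phi$. Apply the argument principle on a small circle about each point of $\cS$ in $-A'<\Im z<0$. The number of zeros minus the number of poles of $\eps z-\Sigma$ equals the corresponding number for $1/G_c$. That number is $1$ at the points $-2\pi i(\Delta+j)$, it is $-1$ at the points $-2\pi i(1-\Delta+j)$, and it is $0$ elsewhere. Thus $G$ has exactly one pole $z_j$ near each point $-2\pi i(\Delta+j)$ in this strip, and no others. Each $z_j$ is simple, and is purely imaginary by symmetry.

The poles of $\Phi$ are disjoint from those of $f$ and of $G$. The two formulas for $n$ in \eqref{eq:cont} therefore show that the poles of $n$ in $-A'<\Im z<0$ are simple and lie among the $z_j$. So $P$ in \eqref{eq:P} is a linear combination of the functions $e^{-iz_jt}$. In the lower half of the enlarged strip, the poles of $\Phi$ are then simple and are sums of $p$ of the $z_j$. The only such sums whose limits lie above $\Im z=-2\pi(3-\Delta)$ are $pz_0$ and $(p-1)z_0+z_1$. This proves $(*)$ for every $A<2\pi(3-\Delta)$, and the description of the poles of $G$ follows.
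\end{proof}

\end{document}
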